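\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{defi}[theor]{Definition}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\var}{{\rm Var}}
\newcommand{\Corr}{{\rm Corr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\avg}{avg}

\title{Community Recovery beyond Low Degree Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

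\begin{document}

\begin{abstract}
We study whether low degree lower bounds predict the complexity of community recovery. For broadcasting on trees, Huang and Mossel showed that low degree polynomials fail below the Kesten-Stigum bound, even when Belief Propagation succeeds in linear time. For stochastic block models, lower bounds of the same kind are read as evidence that no efficient algorithm exists.

We show that this reading can be wrong by almost the largest possible margin. We construct a block model on $n$ vertices, with polylogarithmically many communities of equal expected degree, which lies below the Kesten-Stigum bound. A message passing algorithm recovers every label in nearly linear time, under any constant amount of noise. Yet polynomials of degree $n/{\rm polylog}(n)$ do not achieve even weak recovery, and they cannot tell the model from one in which almost all vertices belong to a single community.

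We also give a fixed block model of constant degree in which a polynomial time algorithm recovers $99\%$ of the labels, while Belief Propagation recovers at most $1\%$ and polynomials of degree $cn$ fail. Finally, we show that every reconstructible symmetric chain which is a factor of two below the Kesten-Stigum bound gives a counterexample on a layered random graph.
\end{abstract}

\maketitle

\section{Introduction}

A common way to locate the computational threshold of an inference problem is to find the point where low degree polynomials stop working. The \emph{low degree heuristic} postulates that, on natural problems, polynomials of degree $O(\log n)$ are as powerful as polynomial time algorithms. More generally, it postulates that failure at degree $D$ rules out running time $\exp(D/{\rm polylog}(n))$. See \cite{HS17,Hop18} for its origin, \cite{SW22} for estimation problems, and \cite[Section 3.2]{Wein25} for the formulation just given.

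The stochastic block model is one of the main applications. Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ11} predicted that Belief Propagation (BP) is optimal among efficient algorithms for this model, and in particular that efficient weak recovery stops at the Kesten-Stigum bound $d\lambda^2=1$. Efficient algorithms are known above the bound \cite{AS18}. Below it, much of the rigorous evidence for the prediction consists of low degree lower bounds, for a fixed number of communities \cite{HS17,BBKMW21,SW25} and for a growing number \cite{CMSW25}.

The local limit of the block model is broadcasting on trees, and there the heuristic is known to fail. Following Koehler and Mossel \cite{KM22}, Huang and Mossel proved that below the Kesten-Stigum bound the root of a tree with $N$ leaves has vanishing correlation with polynomials of degree $c\log N$ \cite{HM24}, and later of degree $N^c$ \cite{HM25}. For many such chains BP reconstructs the root in linear time. They interpret the degree as a measure of the \emph{depth} of the computation rather than of its running time. A fixed tree, however, lacks the permutation symmetry of the problems for which the heuristic was proposed. This leaves open the question that matters for its users:

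\begin{quote}
\emph{Does the same failure occur in the block model itself? Can an efficient algorithm which tolerates noise recover communities that low degree polynomials cannot see?}
\end{quote}

We prove that the answer is yes.

Other counterexamples to the heuristic are known. Gaussian elimination and lattice reduction beat it on problems with little or no noise \cite{ZSWB22}. Error correcting codes give noisy examples without permutation symmetry \cite{HW21,BLRS26}. Hopkins' conjecture on testing against a product measure was refuted in quasi-polynomial time in \cite{BHJK25} and in polynomial time in \cite{Mao26}, in both cases by algebraic algorithms; see also \cite{CL26,JV26}. To our knowledge no counterexample was known for recovery in a block model. It was known that communities of sublinear size can permit efficient recovery below the Kesten-Stigum bound \cite{HWX18,CMSW25}. What is new in our example is that polynomials miss this recovery, up to almost linear degree.

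\subsection{Definitions and Main Results}

\begin{defi}[Block Model]
Let $\pi$ be a positive probability vector on $[q]$ and let $W$ be a symmetric $q\times q$ matrix with entries in $[0,n]$. In the block model $(\pi,W)$, the vertices $v\in[n]$ receive independent labels $\sigma_v\sim\pi$. Given the labels, each pair $uv$ is an edge of the graph $G$ independently with probability $W(\sigma_u,\sigma_v)/n$. Only $G$ is observed.
\end{defi}

Let $\bW$ be the self-adjoint operator $(\bW w)(a)=\sum_b\pi_bW(a,b)w(b)$ on $L^2(\pi)$. The model has \emph{degree $d$} if $\bW 1=d$. In this case $\bW/d$ is the transition matrix of the associated broadcast process, and $\lambda$ denotes the second largest absolute value of its eigenvalues. To add \emph{noise of rate $\eta$} means to select each pair of vertices with probability $\eta$ and resample it as in $G(n,d/n)$.

Polynomials are always real polynomials in the edge indicators $G_e$, and $\|\cdot\|$ denotes the $L^2$ norm of a random variable.

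\begin{defi}[Low Degree Correlation]
Let $\zeta=\one\{\sigma_1=\sigma_2\}/\pi_{\sigma_1}-1$, so that $\E\zeta=0$ and $\|\zeta\|^2=q-1$. We set
$$
\Corr_{\le D}:=\sup_{\deg f\le D}\frac{\E[f(G)\,\zeta]}{\|f(G)\|\,\|\zeta\|}.
$$
\end{defi}

For uniform $\pi$, the variable $\zeta$ is a multiple of the centered indicator that two vertices share a community. The statement $\Corr_{\le D}\to0$ is then the usual meaning of low degree hardness of weak recovery.

Our main result is the following.

\begin{theor}\label{thm:main}
There are absolute constants $C,c>0$ with the following property. For every fixed $\theta\in(0,1]$ there is a sequence of block models $\PP=\PP_{n,\theta}$ of degree $d$, with
$$
q,\,d\le(\log n)^C,\qquad \min_{a,b}W(a,b)\ge d/3,\qquad d\lambda^2=O(1/\log n),
$$
such that the following hold with $D=n/(\log n)^C$.
\begin{enumerate}
\item An algorithm running in time $n(\log n)^C$ outputs all the labels $\sigma_1,\dots,\sigma_n$ correctly with probability $1-o(1)$.
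\item $\Corr_{\le D}\to0$.
\item There is a block model $\QQ=\QQ_{n,\theta}$ of degree $d$ in which one community has mass $1-o(1)$. The algorithm distinguishes $\PP$ from $\QQ$ with error $o(1)$, while uniformly over $f$ of degree at most $D$,
$$
|\E_\PP f-\E_\QQ f|\le o(1)\sqrt{\var_\PP f+\var_\QQ f}.
$$
\item There is $b:[q]\to\{0,1\}$ such that, uniformly over $f$ of degree at most $n^{c/\log\log n}$,
$$
\PP\big\{\one\{f(G)>0\}=b(\sigma_1)\big\}\le\tfrac12+o(1).
$$
\end{enumerate}
Noise of rate $\eta<1$ turns $\PP_{n,\theta}$ and $\QQ_{n,\theta}$ into $\PP_{n,(1-\eta)\theta}$ and $\QQ_{n,(1-\eta)\theta}$.
\end{theor}

From (2), the heuristic would predict running time $\exp(n^{1-o(1)})$, which is essentially the cost of exhaustive search. Part (3) gives the same wrong prediction for testing between two planted models, in the framework of \cite{RSWY23}. Part (4) shows that the failure is not caused by rare events on which a polynomial is large. It applies equally to polynomials which are accurate only with high probability, and to ratios of polynomials.

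The number of communities in Theorem \ref{thm:main} grows with $n$. If we give up tolerance to noise, the model can be fixed, and then BP is beaten as well.

\begin{theor}\label{thm:fixed}
For every $\varepsilon>0$ there are constants $c,\delta>0$ and a block model $(\pi,W)$, not depending on $n$, such that the following hold.
\begin{enumerate}
\item With probability $1-o(1)$, a polynomial time algorithm recovers at least $(1-\varepsilon)n$ labels, up to a permutation of $[q]$.
\item $\Corr_{\le cn}\le\varepsilon+o(1)$.
\item Reveal each label independently with probability $\delta$. For every fixed $r$, any guess of $\sigma_1$ based on the radius $r$ neighborhood of vertex $1$ and the labels revealed in it is correct with probability at most $\varepsilon+o(1)$. In particular, this holds for any fixed number of iterations of BP.
\end{enumerate}
\end{theor}

So BP is not optimal among polynomial time algorithms for general sparse block models.

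Both constructions use a bilinear form over $\F$. Our last result shows that the failure of the heuristic does not depend on algebraic structure. Let $M$ be a symmetric, irreducible and aperiodic $q\times q$ transition matrix, whose eigenvalues have second largest absolute value $\lambda$, and let $a>1$. The \emph{layered model} has layers $V_0,\dots,V_\ell$ of $n$ vertices each, with independent uniform labels. Vertices $u,v$ in consecutive layers are adjacent with probability $aqM_{\sigma_u\sigma_v}/n$, and there are no other edges. We observe the graph, the layers, and the labels on $V_0$.

\begin{theor}\label{thm:general}
Suppose that $2a\lambda^2<1$. Suppose also that for some $\gamma>0$, in the broadcast process with matrix $M$ on a Poisson$(a)$ Galton-Watson tree, the root can be guessed from the tree and the labels at any given depth with probability at least $1/q+\gamma$. Then there are $\kappa,c>0$ such that for $\ell=\lfloor\kappa\log n\rfloor$ and $v\in V_t$ with $t=t(n)\to\infty$:
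\begin{enumerate}
\item One pass of BP through the layers, using $O(n\ell)$ operations in expectation, guesses $\sigma_v$ with probability at least $1/q+\gamma-o(1)$.
\item Every polynomial of degree at most $\exp(ct/\log t)$, with coefficients depending arbitrarily on the labels on $V_0$, has correlation $o(1)$ with every function of $\sigma_v$.
\end{enumerate}
\end{theor}

For example, the theorem applies to planted $q$-colorings with $q\ge32$ and $a=4q\log q$. Here $\lambda=1/(q-1)$, and the probability $p_t$ that the labels at depth $t$ determine the root satisfies $p_{t+1}=(1-e^{-ap_t/(q-1)})^{q-1}\ge1/2$ by induction.

\begin{rem}
We do not disprove the Kesten-Stigum conjecture for weak recovery in a fixed model of degree $d$, such as the symmetric one. The model in Theorem \ref{thm:main} has some very small communities, and it is easy to distinguish from $G(n,d/n)$. The model in Theorem \ref{thm:fixed} has unequal expected degrees and zero entries in $W$. What the theorems show is that a low degree lower bound for a block model does not by itself imply that recovery is hard.
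\end{rem}

\subsection{Balanced Subgraphs and Proof Overview}

In Theorem \ref{thm:main}, almost every label has the form $(t,X,y)$. Here $t$ is a layer number, $X\in\F^{k+1}$ is called the \emph{secret}, and $y\in\F^k$ is called the \emph{mark}. Write $\bar y=(1,y)$. For two vertices $u,v$ in consecutive layers, the edge probability is biased up or down according to the bit
$$
\ip{X_u}{\bar y_v}+\ip{X_v}{\bar y_u}.
$$
The proof rests on three ideas.

\medskip
{\bf I. Decoding one layer at a time:} If the labels in layer $t$ are known, then a vertex in layer $t+1$ can read off its label from its edges to layer $t$. The process is started by a tiny dense community, followed by a chain of communities of doubling sizes. This is the mechanism of spatial coupling in coding theory \cite{KRU11} and of seeding in compressed sensing \cite{KMSSZ12}. Each layer is a small part of the graph, which keeps the model below the Kesten-Stigum bound.

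\medskip
{\bf II. Monomials must branch:} Reveal the marks and average a monomial over the secrets. The only subgraphs which contribute are those in which, at every vertex, the vectors $\bar y_u$ of the neighbors sum to zero. Such a subgraph has no leaves, and a vertex of degree two requires two marks to coincide. Since small subgraphs of a random graph are sparse, it has to grow geometrically as it approaches the first layer. If it starts at distance $C\log n$ from that layer, it has almost linear size. Arguments of this kind are familiar from Tanner codes \cite{Tan81} and random parity constraints \cite{Gri01,Sch08}. Here the coefficients of the parity constraints are part of the hidden labels, and this is what places the construction in an ordinary block model.

\medskip
{\bf III. Hiding the layers:} The bias has mean zero, so the layer of a vertex affects the graph only through the terms in II. The same cancellation therefore hides the whole label.

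\medskip
The paper is organized as follows.
\begin{itemize}
\item In Section \ref{sec:tools} we introduce balanced subgraphs and state the facts about them that we need.
\item In Section \ref{sec:model} we define the model and derive Theorem \ref{thm:main} from three propositions.
\item In Sections \ref{sec:alg}, \ref{sec:moments} and \ref{sec:signs} we prove these propositions.
\item In Sections \ref{sec:fixed} and \ref{sec:general} we prove Theorems \ref{thm:fixed} and \ref{thm:general}.
\item Appendix \ref{sec:app} contains the estimates on random graphs.
\end{itemize}

\section{Additional Notations and Tools}\label{sec:tools}

Throughout, $n$ is large, and ``with high probability'' means with probability $1-o(1)$. Let $\cZ=\F^{k+1}\times\F^k$ and $K=|\cZ|=2^{2k+1}$. We write $z=(X,y)\in\cZ$ and $X=(s,x)\in\F\times\F^k$, and define
$$
\chi(z,z'):=(-1)^{\ip{X}{\bar y'}+\ip{X'}{\bar y}}=(-1)^{s+s'+\ip{x}{y'}+\ip{x'}{y}}.
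$$
Averaging over $z''\in\cZ$, we have
\begin{equation}\label{eq:orth}
\avg_{z''}\chi(z,z'')=0,\qquad
\avg_{z''}\chi(z,z'')\chi(z',z'')=(-1)^{s+s'}\one\{x=x',\,y=y'\}.
\end{equation}

\begin{defi}
Let $F$ be a graph whose vertices carry marks $y_v\in\F^k$. Put $\partial_F(v):=\sum_{u:\,uv\in F}\bar y_u$. The vertex $v$ is {\bf balanced} in $F$ if $\partial_F(v)=0$.
\end{defi}

A balanced vertex has even degree. If its degree is two, then its two neighbors have the same mark. The reason for the definition is the identity
\begin{equation}\label{eq:product}
\prod_{uv\in F}\chi(z_u,z_v)=\prod_{v}(-1)^{\ip{X_v}{\partial_F(v)}}.
\end{equation}
The average of \eqref{eq:product} over $X_v$ vanishes unless $v$ is balanced.

\begin{lemma}\label{lem:marks}
Let $F$ be a connected graph with $m\ge2$ vertices and at most $1.05m$ edges. For independent uniform marks, the probability that at most $m/10$ vertices of $F$ are unbalanced is at most $2^m2^{-km/4}$.
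\end{lemma}

\begin{proof}
Fix a set $Z$ of at most $m/10$ vertices, and suppose that all vertices outside $Z$ are balanced. Let $Z'$ be the set of vertices outside $Z$ of degree at least $4$. All remaining vertices have degree $2$. Since $\sum_v(\deg v-2)\le m/10$, we get $2|Z'|\le m/10+|Z|\le m/5$, and so
$$
\sum_{v\in Z\cup Z'}\deg v\le m/10+2|Z|+2|Z'|\le m/2 .
$$
Hence at least $m/2$ vertices have a neighbor outside $Z\cup Z'$. Each of them has the same mark as the other neighbor of that neighbor. These equalities are determined by $F$ and $Z$, and they place at least $m/2$ vertices in classes of size at least two. They hold with probability at most $2^{-km/4}$. It remains to sum over $Z$.
\end{proof}

In the rest of this section we assume
\begin{equation}\label{eq:Lambda}
100\le\Lambda\le(\log n)^6,\qquad 2^k\ge\Lambda^{10},\qquad m_*:=n/\Lambda^{41},
\end{equation}
and $H\sim G(n,\Lambda/n)$ carries independent uniform marks.

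\begin{defi}
An {\bf obstruction} is a connected subgraph $F\subseteq H$, not necessarily induced, with $2\le m\le m_*$ vertices, of one of the following types:
\begin{enumerate}
\item[(I)] $F$ meets $\{1,2\}$, and all its vertices outside $\{1,2\}$ are balanced;
\item[(II)] $m\ge\log n$, and at most $m/10$ vertices are unbalanced;
\item[(III)] $F$ avoids $\{1,2\}$, and all its vertices are balanced.
\end{enumerate}
\end{defi}

\begin{lemma}\label{lem:graph}
Assume \eqref{eq:Lambda}.
\begin{enumerate}
\item[(a)] With high probability, every set of $m\le m_*$ vertices spans at most $1.05m$ edges of $H$.
\item[(b)] With high probability, $H$ and $(y_v)_{v\ge3}$ are such that there is no obstruction of type I or II for any values of $y_1,y_2$.
\item[(c)] An obstruction of type III exists with probability $O(1/\Lambda)+o(1)$.
\end{enumerate}
\end{lemma}

The proof is a first moment computation, given in Appendix \ref{sec:app}.

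\section{The Model and the Overall Argument}\label{sec:model}

Fix $\theta\in(0,1]$ and set
$$
h=\lceil\log n\rceil,\quad \Delta=h^2,\quad L=h^3,\quad L_0=30h,\quad \Lambda=5h^5,\quad k=\lceil10\log_2\Lambda\rceil .
$$
Then \eqref{eq:Lambda} holds, and $K=\Theta(h^{100})$. Let $J$ be the largest integer with $2^J\le n/(4\Delta KL)$, and put
$$
\alpha=\frac1{KL+1-2^{-J}},\qquad d=\frac{2\Delta}{K\alpha}=(2+o(1))h^5 .
$$

There are $q=KL+J$ communities, of two kinds.
\begin{itemize}
\item For $0\le t<L$ and $z\in\cZ$ there is a community $(t,z)$ of mass $\alpha$. These $K$ communities form \emph{layer} $t$. The layers $t>L_0$, and the vertices in them, are called \emph{far}.
\item For $0\le i<J$ there is a \emph{starter} community $c_i$ of mass $\alpha2^{i-J}$.
\end{itemize}
The masses sum to $1$, and $2\Delta\le n\pi_{c_0}\le8\Delta$. We list the communities of layer $0$, in any order, as $c_J,\dots,c_{J+K-1}$.

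Define two symmetric matrices $S$ and $T$ by
$$
S\big((t,z),(t+1,z')\big)=\frac d2\,\chi(z,z'),\qquad
T(c_0,c_0)=\frac{\Delta}{\pi_{c_0}},\qquad
T(c_i,c_{i+1})=\frac{\Delta}{\pi_{c_i}},
$$
with all entries not determined by these formulas equal to zero. Let $\tau_a=\sum_b\pi_bT(a,b)$ and $\bar\tau=\sum_a\pi_a\tau_a$. Note that $0\le\tau_a\le3\Delta$, and that $\tau_a=0$ in the layers $t\ge1$.

\begin{defi}
The model $\PP$ is given by
\begin{equation}\label{eq:W}
W(a,b)=d+\theta\big(S(a,b)+T(a,b)-\tau_a-\tau_b+\bar\tau\big).
\end{equation}
The model $\QQ$ is given by the same formula, with $S(a,b)$ replaced by $0$ whenever $a$ or $b$ is far.
\end{defi}

Under $\QQ$ all far communities have the same row of $W$, so they can be merged into one community of mass $1-o(1)$. In the proofs we keep them separate. Noise of rate $\eta$ replaces $W$ by $(1-\eta)W+\eta d$, that is, $\theta$ by $(1-\eta)\theta$.

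\begin{lemma}\label{lem:basic}
Both models have degree $d$ and satisfy $d/3\le W\le n$ and $d\lambda\le5\Delta$. Moreover $W(a,b)\le2d\le\Lambda$ whenever $T(a,b)=0$.
\end{lemma}

\begin{proof}
The bounds on $W$ follow from $|S|\le d/2$, $0\le T\le n/2$ and $\Delta=o(d)$. The $\pi$-weighted row sums of $S$ vanish by \eqref{eq:orth}, and so do those of $T(a,b)-\tau_a-\tau_b+\bar\tau$. Hence $\bW1=d$. On functions of mean zero, the quadratic form of $\bW$ is that of the kernel $\theta(S+T)$. By the Schur test its norm is at most
$$
\max_a\sum_b\pi_b\big(|S(a,b)|+T(a,b)\big)\le 2K\alpha\cdot\frac d2+3\Delta=5\Delta. \qedhere
$$
\end{proof}

In particular $d\lambda^2\le25\Delta^2/d=O(1/\log n)$. The rest of Theorem \ref{thm:main} comes from the next three statements.

\begin{prop}\label{prop:alg}
There is an algorithm running in time $n(\log n)^{O(1)}$ which, with high probability, labels every vertex correctly under $\PP$ and leaves every far vertex unlabeled under $\QQ$.
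\end{prop}

Let $A$ be the event that both vertices $1$ and $2$ are far.

\begin{prop}\label{prop:moments}
After enlarging the probability spaces, there is an event $\cG$ with the following properties.
\begin{enumerate}
\item[(a)] $\PP(\cG)=\QQ(\cG)=1-o(1)$, and $\cG$ is independent of $(\sigma_1,\sigma_2)$ under both models.
\item[(b)] Under $\QQ$, conditionally on $A$, the pair $(G,\one_\cG)$ is independent of $(\sigma_1,\sigma_2)$.
\item[(c)] For every polynomial $f$ of degree at most $m_*/2$ and every function $g$,
$$
\E_\PP\big[f(G)g(\sigma_1,\sigma_2)\one_\cG\big]=\E_\QQ\big[f(G)g(\sigma_1,\sigma_2)\one_\cG\big].
$$
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:signs}
Let $b(t,z)=s$ be the first bit of the secret, and let $b=0$ on the starter communities. Uniformly over $f$ of degree at most $n^{1/(200\log\log n)}$,
$$
\PP\big\{\one\{f(G)>0\}=b(\sigma_1)\big\}\le\tfrac12+o(1).
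$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) and the algorithmic claim in (3) follow from Proposition \ref{prop:alg}, and (4) is Proposition \ref{prop:signs}. Take $C$ large enough that $D\le m_*/2$, and let $\deg f\le D$.

For (2), let $q'$ be the number of far communities, so that $q-q'=J+K(L_0+1)=o(q)$. Put
$$
\zeta_1=\one_A\big(\zeta-\E[\zeta\mid A]\big)=\one_A\Big(\frac{\one\{\sigma_1=\sigma_2\}}{\alpha}-\frac1{q'\alpha}\Big).
$$
Then $\|\zeta_1\|^2=q'-1$. Since $\zeta-\zeta_1$ is constant on $A$, it is orthogonal to $\zeta_1$, and $\|\zeta-\zeta_1\|^2=q-q'$. By parts (c) and (b) of Proposition \ref{prop:moments},
$$
\E_\PP[f\zeta_1\one_\cG]=\E_\QQ[f\zeta_1\one_\cG]=0.
$$
Hence, by part (a) and the Cauchy-Schwarz inequality,
$$
|\E_\PP[f\zeta]|\le\|f\|\Big(\|\zeta-\zeta_1\|+\|\zeta_1\|\sqrt{\PP(\cG^c)}\Big)=o(1)\|f\|\|\zeta\|.
$$

For (3), taking $g=1$ gives $\E_\PP[f\mid\cG]=\E_\QQ[f\mid\cG]$. Under either model,
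$$
\big|\E[f\mid\cG]-\E f\big|=\frac{|{\rm Cov}(f,\one_\cG)|}{\PP(\cG)}\le\sqrt{\frac{\PP(\cG^c)}{\PP(\cG)}}\sqrt{\var f},
$$
and the claim follows.
\end{proof}

\section{Recovery in Nearly Linear Time}\label{sec:alg}

In this section we prove Proposition \ref{prop:alg}. The algorithm stops if some degree exceeds $2d$, which has probability $o(1)$. Otherwise it proceeds as follows.

\begin{enumerate}
\item Let $U$ be the set of vertices which lie in a clique of size $4$. Give the label $c_0$ to the vertices of $U$ with at least $2\theta\Delta$ neighbors in $U$, and the label $c_1$ to the other vertices of $U$.
\item For $i=1,\dots,J+K-2$, give the label $c_{i+1}$ to every unlabeled vertex with at least $\theta\Delta/2$ neighbors labeled $c_i$.
\item For $t=0,\dots,L-2$, give the label $(t+1,z)$ to an unlabeled vertex $v$ if $z$ is the unique element of $\cZ$ with
$$
\sum_{u}\chi(z,z_u)\ge\theta\Delta/2,
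$$
where the sum is over the neighbors $u$ of $v$ which have received a label $(t,z_u)$ in layer $t$.
\end{enumerate}

Step (1) takes $O(nd^3)$ operations. In steps (2) and (3), each vertex sends its label to its neighbors once, which takes $O(ndK)$ operations in total.

For $w:[q]\to[-1,1]$, write $N_w(v)=\sum_{u:\,uv\in G}w(\sigma_u)$.

\begin{lemma}\label{lem:conc}
Under either model, with high probability,
$$
|N_w(v)-(\bW w)(\sigma_v)|\le\theta\Delta/10
$$
for every vertex $v$ and every $w$ which is either the indicator of some $c_i$, or equal to some $\chi(z,\cdot)$ on one layer and zero elsewhere.
\end{lemma}

\begin{proof}
Given $\sigma_v=a$, the variable $N_w(v)$ is a sum of $n-1$ independent terms bounded by $1$. Its mean is $(1-1/n)(\bW w)(a)$. The support of $w$ has mass at most $K\alpha$, so both $|(\bW w)(a)|$ and the variance are at most
$$
\sum_{b:\,w(b)\ne0}\pi_bW(a,b)\le2dK\alpha+\tau_a\le7\Delta.
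$$
By Bernstein's inequality the bound fails with probability $\exp(-\Omega(\theta^2\Delta))=n^{-\omega(1)}$. There are only $n(\log n)^{O(1)}$ pairs $(v,w)$.
\end{proof}

\begin{lemma}\label{lem:cliques}
Under either model, with high probability $U=\{v:\sigma_v\in\{c_0,c_1\}\}$.
\end{lemma}

\begin{proof}
Consider a $4$-clique containing a pair $uv$ with $T(\sigma_u,\sigma_v)=0$. It contains a $4$-cycle of which $uv$ is a diagonal. By Lemma \ref{lem:basic}, the expected number of such cliques is at most
$$
\frac{2d}{n}\,{\rm tr}\,\bW^4\le\frac{2qd^5}{n}=o(1).
$$
In any other $4$-clique, $T$ is positive on all six pairs of labels. The support of $T$ is a path with a single loop, at its endpoint $c_0$. So at least three of the labels equal $c_0$, and the fourth is $c_0$ or $c_1$.

Conversely, by Lemma \ref{lem:conc}, with high probability each vertex $v$ with label $c_0$ or $c_1$ has at least $\theta\Delta/2$ neighbors with label $c_0$. Condition on all the labels and on the edges at $v$, and split these neighbors into disjoint triples. The triples form triangles independently, each with probability at least $(\theta/8)^3$. So $v$ has that many neighbors and lies in no $4$-clique with probability $n^{-\omega(1)}$.
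\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alg}]
Assume the conclusions of the two lemmas. Since $d\alpha=2\Delta/K=o(1)$, formula \eqref{eq:W} gives
\begin{equation}\label{eq:path}
(\bW\one_{c_i})(a)=\theta\pi_{c_i}T(a,c_i)+o(1).
\end{equation}
So the number of neighbors in $U$ is within $\theta\Delta/4$ of $3\theta\Delta$ for a vertex with label $c_0$, and within $\theta\Delta/4$ of $\theta\Delta$ for a vertex with label $c_1$. Thus step (1) is correct.

Suppose that $c_0,\dots,c_i$ have been identified. For the label $a$ of a remaining vertex, \eqref{eq:path} equals $\theta\Delta\one\{a=c_{i+1}\}+o(1)$. Thus step (2) is correct, and it ends with all of layer $0$ identified.

Suppose that the layers $0,\dots,t$ have been identified, and let $w$ equal $\chi(z,\cdot)$ on layer $t$ and zero elsewhere. The sum in step (3) is then $N_w(v)$. A remaining vertex has a label $a=(t',z')$ with $t'>t$, and $T(a,\cdot)=0$. The constant $d$ in \eqref{eq:W} contributes nothing to $\bW w$, by \eqref{eq:orth}. The terms involving $\tau$ contribute $O(\Delta K\alpha)=o(1)$. Hence under $\PP$,
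$$
(\bW w)(a)=\theta\Delta\,\one\{t'=t+1\}\,\avg_{z''}\chi(z,z'')\chi(z',z'')+o(1).
$$
By \eqref{eq:orth}, this is $\theta\Delta+o(1)$ if $a=(t+1,z)$, and at most $o(1)$ otherwise. So layer $t+1$ is identified. Under $\QQ$ the same computation holds for $t<L_0$. For $t=L_0$ it gives $(\bW w)(a)=o(1)$ for all far $a$, so no further vertex is labeled.
\end{proof}

\section{Matching of Moments}\label{sec:moments}

In this section we prove Proposition \ref{prop:moments}. We first describe a way to generate the two models.

Sample the labels, and give each starter vertex an independent uniform mark. The marks of all $n$ vertices are then independent and uniform. Independently, sample $H\sim G(n,\Lambda/n)$. A pair $uv$ with both ends in layers $\ge1$ is an edge of $G$ with probability $\one\{uv\in H\}W(\sigma_u,\sigma_v)/\Lambda$, which is at most $1$ by Lemma \ref{lem:basic}. Any other pair is an edge with probability $W(\sigma_u,\sigma_v)/n$.

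Let $\cR$ consist of $H$, all the marks, all the layer numbers, and the full labels of the starter vertices and of the vertices in layers $0$ and $1$. Given $\cR$, the secrets $X_v$ in the layers $\ge2$ are independent and uniform. Let $H'$ be the set of edges of $H$ which join two consecutive layers, both $\ge1$. Given $\cR$ and the secrets, the edges of $G$ are independent, and $e=uv$ is present with probability
\begin{equation}\label{eq:edge}
p_e+\beta_e\,\chi(z_u,z_v).
\end{equation}
Here $p_e$ is a function of $\cR$ which is the same in both models. Under $\PP$, we have $\beta_e=\theta d/(2\Lambda)$ for $e\in H'$, and the second term is absent for other pairs. Under $\QQ$, it is also absent when $e$ has a far endpoint.

Let $\cG$ be the event that $H$ has no obstruction for any values of $y_1,y_2$.

\begin{lemma}\label{lem:growth}
Assume $\cG$. Let $F\subseteq H'$ be a set of at most $m_*/2$ edges such that every vertex in a layer $\ge2$, other than $1$ and $2$, is balanced in $F$. Then no edge of $F$ has a far endpoint.
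\end{lemma}

\begin{proof}
Suppose that $v$ is a far endpoint of an edge of $F$. For $1\le t\le L_0$, let $C_t$ be the component of $v$ in the restriction of $F$ to the layers $\ge t$, and let $m_t$ be its number of vertices. Then $C_{t+1}\subseteq C_t$ and $2\le m_t\le m_*$. Since $1.05^{25h}>n$, there is $t\le25h$ with $m_t\le1.05\,m_{t+1}$.

A vertex of $C_t$ in a layer $>t$ keeps all of its $F$-edges in $C_t$. So it is balanced in $C_t$, unless it is $1$ or $2$. If $C_t$ has no vertex in layer $t$, it is therefore an obstruction of type I or III.

Otherwise $C_t$ meets every layer from $25h$ to $30h$, so $m_t\ge5h$. At most $m_t-m_{t+1}\le m_t/20$ of its vertices are in layer $t$. Hence at most $m_t/20+2\le m_t/10$ of its vertices are unbalanced, and $C_t$ is an obstruction of type II. Both cases contradict $\cG$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moments}]
The event $\cG$ depends only on $H$ and $(y_v)_{v\ge3}$. Together with Lemma \ref{lem:graph} and $\Lambda\to\infty$, this gives (a). Under $\QQ$, the edge probabilities do not change when one far label is replaced by another. This gives (b).

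For (c) we may take $f=\prod_{e\in B}G_e$ with $|B|\le m_*/2$. By \eqref{eq:edge} and \eqref{eq:product}, under either model,
$$
\E[fg\mid\cR]=\sum_{F\subseteq B\cap H'}\ \prod_{e\in B\setminus F}p_e\prod_{e\in F}\beta_e\cdot
\E\Big[g(\sigma_1,\sigma_2)\prod_v(-1)^{\ip{X_v}{\partial_F(v)}}\,\Big|\,\cR\Big].
$$
The last expectation is the same in both models. It vanishes if some vertex in a layer $\ge2$, other than $1$ and $2$, is unbalanced in $F$. On $\cG$, Lemma \ref{lem:growth} shows that the remaining sets $F$ have no far endpoint. For these sets the factors $\beta_e$ agree in the two models. Since $\cR$ has the same law in both, (c) follows.
\end{proof}

\section{Signs of Polynomials}\label{sec:signs}

In this section we prove Proposition \ref{prop:signs} by embedding a large parity in the problem. We use the following result.

\begin{theor}[Aspnes, Beigel, Furst and Rudich \cite{ABFR94}]\label{thm:ABFR}
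If $p$ is a real polynomial of degree $D'$ on $\{0,1\}^N$, then $\one\{p>0\}$ agrees with parity on at most a fraction $\frac12+O((D'+1)/\sqrt N)$ of the inputs. The same holds for the negation of parity.
\end{theor}

We keep the notation of Section \ref{sec:moments}, and set
$$
j=\Big\lfloor\frac{\log n}{4\log\Lambda}\Big\rfloor,\qquad N=\lfloor2^{j/2}\rfloor .
$$
A \emph{shift} is a family $\xi=(\xi_v)$ of vectors in $\F^{k+1}$ which vanishes outside the layers $\ge2$ and has $\xi_1=(1,0,\dots,0)$. It \emph{flips} the edge $uv\in H'$ if $\ip{\xi_u}{\bar y_v}+\ip{\xi_v}{\bar y_u}=1$. Adding $\xi$ to the secrets changes $b(\sigma_1)$, and it changes the probability \eqref{eq:edge} only on the flipped edges.

\begin{lemma}\label{lem:shifts}
With high probability over $\cR$, there are shifts $\xi^1,\dots,\xi^N$ such that each edge of $H'$ is flipped by fewer than $h$ of them.
\end{lemma}

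\begin{proof}
With high probability the following three statements hold. First, vertex $1$ is far. Second, the ball of radius $j+1$ around it in $H$ is a tree, since the probability that it contains a cycle is $O(j\Lambda^{2j+3}/n)$. Third, every path $1=v_0,v_1,\dots,v_{j+1}$ in $H$ has $y_{v_{i-1}}\ne y_{v_{i+1}}$ for at least $j/2$ indices $i\in[j]$, since the expected number of other paths is at most $\Lambda^{j+1}2^j2^{-kj/2}=o(1)$.

Root the ball of radius $j+1$ in $H'$ at vertex $1$. It lies in the layers $\ge2$, because $j\le h$. Define a random shift from the root downwards. Let $v$ have depth between $1$ and $j$, and let $u$ be its parent. If $\ip{\xi_u}{\bar y_v}=0$, put $\xi_v=0$. Otherwise choose $\xi_v$ uniformly subject to $\ip{\xi_v}{\bar y_u}=1$. Put $\xi_v=0$ at all other vertices $v\ne1$.

By construction, only edges between the depths $j$ and $j+1$ can be flipped. If the last edge of the path $v_0,\dots,v_{j+1}$ is flipped, then $\ip{\xi_{v_i}}{\bar y_{v_{i+1}}}=1$ for every $i\in[j]$. When $y_{v_{i-1}}\ne y_{v_{i+1}}$, the vectors $\bar y_{v_{i-1}}$ and $\bar y_{v_{i+1}}$ are linearly independent. In that case the $i$th condition has probability $1/2$ given the earlier ones. Thus each edge is flipped with probability at most $2^{-j/2}$.

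Take $N$ independent copies. At most $n$ edges can be flipped, so the probability that some edge is flipped at least $h$ times is at most $n\binom Nh2^{-jh/2}\le n/h!<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:signs}]
Fix $\cR$ and shifts as in Lemma \ref{lem:shifts}. Sample the secrets $X$, independent uniform variables $U_e\in[0,1]$, and a uniform $\omega\in\{0,1\}^N$. Let $G(\omega)$ contain $e$ when $U_e$ is less than the probability \eqref{eq:edge} computed from the secrets $X+\sum_i\omega_i\xi^i$. These secrets are again uniform, so together with $G(\omega)$ they have the law of $\PP$ given $\cR$.

Now fix $X$ and $(U_e)$. Each indicator $G_e(\omega)$ depends on fewer than $h$ coordinates of $\omega$, so $f(G(\omega))$ is a polynomial in $\omega$ of degree at most $h\deg f$. On the other hand, $b(\sigma_1)$ is the parity of $\omega$ or its negation. By Theorem \ref{thm:ABFR}, the probability of success is at most $\frac12+O((h\deg f+1)/\sqrt N)$. Finally,
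$$
\log\sqrt N=\Big(\frac{\log2}{80}+o(1)\Big)\frac{\log n}{\log\log n},
$$
and $\frac{\log2}{80}>\frac1{200}$.
\end{proof}

\section{A Fixed Block Model}\label{sec:fixed}

In this section we prove Theorem \ref{thm:fixed}. If the marks are known and there is no noise, then every edge gives a linear equation in the secrets. We add communities which expose the marks. The difficulty is that Gaussian elimination tolerates no wrong equation, while at constant degree some marks cannot be recovered.

Let $k$ be a large constant. The $O(\cdot)$ and $\Omega(\cdot)$ terms in this section hide absolute constants. There are two kinds of communities.
\begin{itemize}
\item There are $14k$ \emph{anchor} communities $(j,b)\in[7k]\times\F$, each of mass $k^{-2}$. We also number them by $i\in[14k]$.
\item There are $2^{8k+1}$ \emph{main} communities $(X,\rho)$, which share the remaining mass $\mu=1-14/k$ equally. Here $X\in\F^{k+1}$ and $\rho=(y,r)\in\F^k\times\F^{6k}$. We put $z=(X,y)$.
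\end{itemize}
The matrix $W$ is given by
\begin{align*}
W(i,i')&=k^5(i+i'),\\
W\big((X,\rho),(j,b)\big)&=k^4\,\one\{\rho_j=b\},\\
W\big((X,\rho),(X',\rho')\big)&=k^3\,\one\big\{\chi(z,z')=(-1)^{\ip r{r'}}\big\}.
\end{align*}
With $\Lambda=28k^6$, condition \eqref{eq:Lambda} holds and $W\le\Lambda$. So we may generate $G$ by keeping each edge $uv$ of $H\sim G(n,\Lambda/n)$ with probability $W(\sigma_u,\sigma_v)/\Lambda$. Anchor vertices are given independent uniform marks.

The \emph{type} $a_v$ of a vertex is its label if it is an anchor, and $\rho_v$ otherwise. There are $q_0=2^{7k}+14k$ types. The types $\rho$ and $(j,b)$ are \emph{incompatible} if $\rho_j\ne b$. No edge joins incompatible types.

\subsection{Recovery of the types without errors}

The next proof follows the uncoloring idea of Alon and Kahale \cite{AK97}.

\begin{lemma}\label{lem:types}
A polynomial time algorithm outputs a set $U$ and types $(\hat a_v)_{v\in U}$ such that, with high probability, $|U|\ge(1-1/k)n$ and $\hat a_v=a_v$ for every $v\in U$.
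\end{lemma}

\begin{proof}
The expected degree of a main vertex is at most $8k^3$. That of anchor $i$ is $14k^4i+\Theta(k^5)$, where the second term does not depend on $i$. Classify each vertex as main or as a particular anchor according to the nearest expected degree. This fails with probability $e^{-\Omega(k^3)}$. For a vertex classified as main, set $\hat\rho_j=1$ if and only if it has a neighbor classified as $(j,1)$. A main vertex expects $k^2$ neighbors in each compatible anchor community. So we obtain provisional types $\hat a_v$, each of which is wrong with probability $O(ke^{-k^2})$.

For distinct types $a,a'$, a vertex of type $a$ expects at least $k^2-o(1)$ neighbors whose type is incompatible with $a'$. Such neighbors are:
\begin{itemize}
\item for $a=\rho$ and $a'=\rho'$, the anchors $(j,\rho_j)$ for a coordinate with $\rho_j\ne\rho'_j$;
\item for $a=\rho$ and $a'=(j,b)$, the main vertices whose $j$th coordinate differs from $b$;
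\item for an anchor $a$ and $a'=\rho'$, the anchors $(1,1+\rho'_1)$;
\item for $a=(j,b)$ and $a'=(j',b')$, the main vertices with $\rho_j=b$ and $\rho_{j'}\ne b'$.
\end{itemize}
Let $Z_0$ be the set of vertices $v$ such that $\hat a_v\ne a_v$, or such that for some $a'\ne a_v$ fewer than five neighbors of $v$ have a type incompatible with $a'$. Each vertex lies in $Z_0$ with probability $O(q_0k^8e^{-k^2})\le e^{-k^2/2}$. This event is determined by the labeled neighborhood of radius $2$, and the neighborhoods of two vertices are asymptotically independent. By Chebyshev's inequality, with high probability $|Z_0|\le n_0:=\lceil2e^{-k^2/2}n\rceil$. Note that $2n_0\le m_*$. We also assume the conclusion of Lemma \ref{lem:graph}(a).

Call a set $U$ \emph{consistent} if every $v\in U$ has, for every $a'\ne\hat a_v$, at least three neighbors $u\in U$ with $\hat a_u$ incompatible with $a'$. A union of consistent sets is consistent. The algorithm outputs the largest consistent set $U$, which it finds by deleting violating vertices one at a time.

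Suppose that $v\in U$ has $\hat a_v\ne a_v$. Taking $a'=a_v$, we find three neighbors $u\in U$ with $\hat a_u$ incompatible with $a_v$. They all have $\hat a_u\ne a_u$. So the wrongly typed vertices of $U$ span a graph of minimum degree $3$ on at most $n_0$ vertices. By Lemma \ref{lem:graph}(a), there are none.

To bound $|U|$, start from $Z_0$ and repeatedly add a vertex with at least three neighbors in the current set. After $n_0$ steps we would have at most $2n_0$ vertices spanning at least $3n_0$ edges. So the process stops earlier. A vertex outside the final set has the correct provisional type and at most two neighbors in that set. Hence the complement of the final set is consistent, and $|U|\ge n-2n_0$.
\end{proof}

\subsection{The linear system}

\begin{proof}[Proof of Theorem \ref{thm:fixed}(1)]
Let $U'$ be the set of main vertices in $U$. By Gaussian elimination, the algorithm finds any solution $(\hat X_v)_{v\in U'}$ of
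$$
\ip{\hat X_u}{\bar y_v}+\ip{\hat X_v}{\bar y_u}=\ip{r_u}{r_v}\qquad\text{for all edges $uv$ of $G$ inside $U'$}.
$$
It outputs the labels $(\hat X_v,\hat a_v)$ on $U'$ and $\hat a_v$ on $U\setminus U'$. The true secrets $X$ are a solution, by Lemma \ref{lem:types}. Put $w_v=\hat X_v+X_v$ on $U'$, and $w_v=0$ at the other main vertices. We show that $w_v$ is almost a function of $y_v$.

For a family $Y=(Y_v)$ of vectors in $\F^{k+1}$ indexed by the main vertices, write
$$
\phi_Y(u,v)=(-1)^{\ip{Y_u}{\bar y_v}+\ip{Y_v}{\bar y_u}},\qquad\psi(u,v)=(-1)^{\ip{r_u}{r_v}}.
$$
Below, $\avg$ is the average over ordered pairs of main vertices. We assume, as we may with high probability, that each type has $(1+o(1))$ times its expected size.

Condition on the labels. Fix a set of main vertices and a family $Y$ such that more than $n^2/k$ pairs in the set have $\psi\phi_X=1$ and $\phi_Y=-1$. The probability that none of these pairs is an edge is at most $e^{-k^2n}$. There are at most $2^{(k+2)n}$ choices of the set and of $Y$. Since $\phi_w=1$ on all edges inside $U'$, a union bound shows that with high probability
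\begin{equation}\label{eq:few}
\avg\,(1+\psi\phi_X)(1-\phi_w)=O(1/k).
\end{equation}

Next, $\psi$ is nearly orthogonal to every $\phi_Y$. Let $\nu_z(r)$ be the fraction of main vertices with $(Y_v,y_v)=z$ and $r_v=r$. The matrix $((-1)^{\ip r{r'}})$ has norm $2^{3k}$, so
$$
|\avg\psi\phi_Y|\le2^{3k}\Big(\sum_{z}\|\nu_z\|_2\Big)^2\le2^{3k}K\sum_r\Big(\sum_z\nu_z(r)\Big)^2=(1+o(1))2^{1-k}.
$$
We apply this with $Y=X$ and $Y=X+w$. Expanding \eqref{eq:few} then gives $\avg\phi_w\ge1-O(1/k)$.

Let $\nu(s,x,y)$ be the fraction of main vertices with $w_v=(s,x)$ and $y_v=y$. Put $\tilde\nu(x,y)=\nu(0,x,y)-\nu(1,x,y)$ and $\nu^*(y)=\max_{s,x}\nu(s,x,y)$. The matrix $((-1)^{\ip x{y'}+\ip{x'}y})$ has norm $2^k$, so
$$
\avg\phi_w\le2^k\|\tilde\nu\|_2^2\le2^k\sum_y\nu^*(y)\sum_{s,x}\nu(s,x,y)=(1+o(1))\sum_y\nu^*(y).
$$
Hence there is a function $w^*$ with $w_v=w^*(y_v)$ for all but $O(n/k)$ main vertices. The map $(X,y,r)\mapsto(X+w^*(y),y,r)$ is a permutation of the main labels. Up to this permutation, the output is correct on all but $O(n/k)$ vertices.
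\end{proof}

\subsection{The lower bounds}

Let $\cR$ now consist of $H$, the types and the marks. Given $\cR$, the secrets of the main vertices are independent and uniform. Given the secrets as well, the edge probabilities have the form \eqref{eq:edge}, where $p_e$ and $\beta_e$ are functions of $\cR$. The second term appears only for edges of $H$ between main vertices.

\begin{proof}[Proof of Theorem \ref{thm:fixed}(2)]
Let $\zeta_0=\E[\zeta\mid a_1,a_2]$ and $\zeta_1=\zeta-\zeta_0$. The variable $\zeta_0$ is given by the formula for $\zeta$ with types in place of labels. Thus $\|\zeta_0\|^2=q_0-1\le2^{-k}\|\zeta\|^2$.

Given $\cR$, the variable $\zeta_1$ is either zero or a linear combination of nontrivial characters of $(X_1,X_2)$. Let $f$ be a monomial of degree at most $m_*/2$, and expand $\E[f\zeta_1\mid\cR]$ as in Section \ref{sec:moments}. A set $F$ contributes only if all vertices outside $\{1,2\}$ are balanced in $F$ and one of $1,2$ is not. The component of that vertex is then an obstruction of type I. So $\E[f\zeta_1\mid\cR]=0$ on the event in Lemma \ref{lem:graph}(b), and by linearity the same holds for all $f$ of degree at most $m_*/2$. This event is independent of $(\sigma_1,\sigma_2)$. Hence $|\E f\zeta_1|\le o(1)\|f\|\|\zeta_1\|$, and $\Corr_{\le m_*/2}\le2^{-k/2}+o(1)$.
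\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}(3)]
Condition on $\cR$ and on the set of revealed vertices. Suppose that vertex $1$ is main and not revealed. The guess is a function of the indicators $G_e$ and the revealed secrets in a ball of fixed radius around $1$ in $H$. With high probability this ball is a tree.

Take a monomial in these indicators, multiply it by a character of the revealed secrets and by a nontrivial character of $X_1$, and expand as before. The expectation vanishes unless $H$ contains a tree $F\ni1$ with $m\ge2$ vertices in which every vertex other than $1$ is balanced or revealed. If there is no such tree, then $X_1$ is independent of the observations, and the guess is correct with probability at most $2^{-k-1}$.

The expected number of trees in $H$ with $m$ vertices which contain $1$ is at most $(e\Lambda)^m$. A tree with the above property has a revealed leaf, which has probability at most $m\delta$. For $m\ge20$, it also has either at least $m/20$ revealed vertices or at most $m/10$ unbalanced vertices. By Lemma \ref{lem:marks}, this has probability at most $2^m(\delta^{m/20}+2^{-km/4})$. By dominated convergence, the probability that such a tree exists tends to $0$ with $\delta$, uniformly in $n$ and in the radius. For small $\delta$, the guess is therefore correct with probability at most $15/k+o(1)$.
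\end{proof}

Taking $k$ large in terms of $\varepsilon$ completes the proof of Theorem \ref{thm:fixed}.

\section{General Markov Chains}\label{sec:general}

In this section we prove Theorem \ref{thm:general} by reducing it to the following result on trees.

\begin{theor}[Huang and Mossel \cite{HM25}]\label{thm:HM}
Let $M$ be ergodic, and let $d\ge1$ satisfy $d\lambda^2<1$. There is $c_1>0$ such that the following holds. Consider the stationary broadcast process on a tree with all leaves at depth $t$, in which every vertex has at most $Rd^i$ descendants $i$ levels below it, for some $R\ge1$ and all $i$. If $f$ is a sum of functions, each depending on at most $\exp(c_1t/(1+\log R))$ leaves, then
$$
\var\big(\E[f\mid\text{root}]\big)\le e^{-c_1t}\,\var f.
$$
\end{theor}

Fix $2a<d_0<d$ with $d\lambda^2<1$, and let $\kappa=1/(5\log d)$. With high probability each label occurs $n/q+O(n^{2/3})$ times in each layer. We call such labelings \emph{regular}.

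\begin{lemma}\label{lem:ball}
With high probability, the ball of radius $t$ around $v\in V_t$ is a tree with at most $n^{1/4}$ vertices, in which every vertex has at most $t^2d^i$ descendants $i$ levels below it.
\end{lemma}

\begin{proof}
Fix a regular labeling and explore the ball breadth first. Given the past, the number of children of a vertex is a sum of independent Bernoulli variables of total mean at most $d_0$. So the ball has expected size $O(d^t)=O(n^{1/5})$. While at most $n^{1/4}$ vertices have been found, a cycle appears with probability $O(n^{-1/2})$.

Let $Z_i$ be the number of descendants of a given vertex of the exploration which lie $i$ levels below it. Choose $u_0>0$ with $d_0(e^u-1)\le du$ for $0\le u\le u_0$. For such $u$ we have $\E e^{uZ_{i+1}}\le\E e^{duZ_i}$, and therefore $\E e^{u_0Z_i/d^i}\le e^{u_0}$. Hence $Z_i>t^2d^i$ has probability $O(e^{-u_0t^2})$. A union bound over the vertices and over $i\le t$ gives $O(td^te^{-u_0t^2})=o(1)$.
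\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For (1), let the belief at a vertex of $V_0$ be the point mass at its label. Compute the belief at a vertex of $V_{i+1}$ from the beliefs at its neighbors in $V_i$ by the usual BP recursion. The belief at $v$ depends only on the vertices reached from $v$ by paths which descend through the layers. We explore these, revealing labels as we go. For each explored vertex, the numbers of new neighbors of each label in the previous layer are within $O(n^{-1/3})$ in total variation of independent Poisson variables, with means given by the corresponding row of $aM$. By Lemma \ref{lem:ball}, the explored labeled graph can therefore be coupled with the Poisson$(a)$ broadcast tree of depth $t$, with error $o(1)$. This is the standard coupling of \cite{MNS15}. On that tree BP computes the posterior of the root, which proves (1).

For (2), let $B$ be the ball of radius $t-1$ around $v$, and let $\partial B$ be the set of vertices at distance exactly $t-1$. Note that $B\cap V_0=\emptyset$. Let $\cR$ consist of $B$ and $\partial B$, the labels outside $B$, and the status of all pairs except those between $\partial B$ and the complement of $B$. Call $\cR$ \emph{good} if $B$ satisfies the conclusions of Lemma \ref{lem:ball} and the labels outside $B$ are regular. This holds with high probability. Fix a good $\cR$.

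The ball is determined by the pairs which meet $B\setminus\partial B$. So, given $\cR$ and $\sigma_B$, the unrevealed pairs are independent and have their original probabilities. The law of each of them depends on a single label in $\partial B$. Consequently
$$
\bar f:=\E[f\mid\cR,\sigma_B]
$$
is a sum of functions, each depending on at most $\deg f$ of the labels in $\partial B$.

We next compute the law of $\sigma_B$ given $\cR$. The edges of $B$ contribute the weight $\prod_{uu'}M_{\sigma_u\sigma_{u'}}$. The non-edges inside $B$ contribute $1+O(|B|^2/n)$. For $u\in B\setminus\partial B$ and each layer adjacent to that of $u$, the non-edges between $u$ and the vertices of this layer outside $B$ contribute
$$
\prod_{u'}\Big(1-\frac{aqM_{\sigma_u\sigma_{u'}}}n\Big)=\exp\big(-a+O(n^{-1/3})\big).
$$
Hence the law of $\sigma_B$ has density $1+O(n^{-1/12})$ with respect to the stationary broadcast law $\nu$ on the tree $B$.

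Let $\varphi(\sigma_v)$ have mean $0$ and variance $1$. If $\partial B$ is empty, then $\bar f$ is constant and $\E_\nu[\bar f\varphi]=0$. Otherwise delete the branches of $B$ which do not reach $\partial B$, and apply Theorem \ref{thm:HM} with $R=t^2$. If $\deg f\le\exp(ct/\log t)$ and $c$ is small, this gives $|\E_\nu[\bar f\varphi]|\le e^{-c_1(t-1)/2}(\E_\nu\bar f^2)^{1/2}$. By the density bound and Jensen's inequality,
$$
\big|\E[f\varphi\mid\cR]\big|\le\big(e^{-c_1(t-1)/2}+O(n^{-1/12})\big)(\E_\nu\bar f^2)^{1/2}\le o(1)\,\E[f^2\mid\cR]^{1/2}.
$$
Since $|\varphi|\le\sqrt q$, the values of $\cR$ which are not good contribute $o(1)\|f\|$ to $\E[f\varphi]$. Thus $|\E[f\varphi]|\le o(1)\|f\|$. Applying this to $f-\E f$ proves (2).
\end{proof}

\appendix

\section{Subgraphs of Sparse Random Graphs}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:graph}]
Write $p=\Lambda/n$, so that $mp\le\Lambda^{-40}$ for $m\le m_*$.

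(a) Let $m'=\lfloor1.05m\rfloor+1$. The probability that some set of $m$ vertices spans at least $m'$ edges is at most
$$
\Big(\frac{en}m\Big)^m\Big(\frac{em^2p}{2m'}\Big)^{m'}\le\Big(\frac{en}m\Big)^m(2mp)^{1.05m}=\big(2e\Lambda(2mp)^{1/20}\big)^m .
$$
The base of the last power is at most $6/\Lambda$ for $m\le m_*$, and it is $n^{-\Omega(1)}$ for $m\le\log n$. So the sum over $m$ is $o(1)$. From now on we consider only subgraphs with at most $1.05m$ edges.

(b) and (c). Put $A_m=(e^2\Lambda)^m$. A connected subgraph consists of a spanning tree and a set of further edges. So for $2\le m\le m_*$, the expected number of connected subgraphs of $H$ with $m$ vertices is at most
$$
\binom nm m^{m-2}p^{m-1}(1+p)^{m^2/2}\le\frac{A_m}{m^2p}.
$$
For subgraphs with a cycle, the factor $(1+p)^{m^2/2}$ may be replaced by $(1+p)^{m^2/2}-1\le m^2pe^m$. By symmetry, prescribing one vertex multiplies these bounds by $m/n$, and prescribing two multiplies them by at most $(m/n)^2$. The expected number is therefore at most
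\begin{itemize}
\item $nA_m$ for all connected subgraphs;
\item $A_m$ for those with a cycle;
\item $A_m$ for those which meet $\{1,2\}$;
\item $3mA_m/n$ for those which contain both $1$ and $2$, or one of them and a cycle.
\end{itemize}

A vertex of degree one is never balanced. So an obstruction of type III contains a cycle, and an obstruction of type I belongs to the last class above. For $m\le\sqrt{\log n}$ we have $A_m=n^{o(1)}$. Hence, with high probability, every obstruction of type I has more than $\sqrt{\log n}$ vertices, whatever the marks.

In all remaining cases an obstruction has at most $m/10$ unbalanced vertices. By Lemma \ref{lem:marks}, a given subgraph has this property with probability at most $2^m2^{-km/4}$. For types I and II, allowing arbitrary values of $y_1,y_2$ costs a factor $4^k$, which is at most $2^{km/20}$ because $m\ge40$. For all three types the probability is thus at most $2^m2^{-km/5}\le(2/\Lambda^2)^m$.

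Let $\epsilon=2e^2/\Lambda<0.15$. The expected numbers of remaining obstructions of types I, II and III are at most
$$
\sum_{m>\sqrt{\log n}}\epsilon^m=o(1),\qquad n\sum_{m\ge\log n}\epsilon^m=o(1),\qquad\sum_{m\ge2}\epsilon^m=O(1/\Lambda),
$$
respectively.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS18} E. Abbe and C. Sandon. Proof of the achievability conjectures for the general stochastic block model. \emph{Comm. Pure Appl. Math.} 71, 2018.

\bibitem{AK97} N. Alon and N. Kahale. A spectral technique for coloring random 3-colorable graphs. \emph{SIAM J. Comput.} 26, 1997.

\bibitem{ABFR94} J. Aspnes, R. Beigel, M. Furst and S. Rudich. The expressive power of voting polynomials. \emph{Combinatorica} 14, 1994.

\bibitem{BBKMW21} A. S. Bandeira, J. Banks, D. Kunisky, C. Moore and A. S. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. arXiv:2008.12237.

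\bibitem{BLRS26} J. B{\l}asiok, P. Lou, A. Rosen and M. Sudan. Expanders meet Reed-Muller: easy instances of noisy $k$-XOR. arXiv:2604.04188.

\bibitem{BHJK25} R.-D. Buhai, J.-T. Hsieh, A. Jain and P. K. Kothari. The quasi-polynomial low-degree conjecture is false. \emph{FOCS}, 2025.

\bibitem{CL26} X. Chen and S. Li. Low-degree hardness rules out eigenvalue tests but not eigenvector tests. arXiv:2611.34728.

\bibitem{CMSW25} B. Chin, E. Mossel, Y. Sohn and A. S. Wein. Stochastic block models with many communities and the Kesten-Stigum bound. arXiv:2503.03047.

\bibitem{DKMZ11} A. Decelle, F. Krzakala, C. Moore and L. Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E} 84, 2011.

\bibitem{Gri01} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.} 259, 2001.

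\bibitem{HWX18} B. Hajek, Y. Wu and J. Xu. Recovering a hidden community beyond the Kesten-Stigum threshold in $O(|E|\log^*|V|)$ time. arXiv:1510.02786.

\bibitem{HW21} J. Holmgren and A. S. Wein. Counterexamples to the low-degree conjecture. \emph{ITCS}, 2021.

\bibitem{Hop18} S. B. Hopkins. \emph{Statistical Inference and the Sum of Squares Method}. PhD thesis, Cornell University, 2018.

\bibitem{HS17} S. B. Hopkins and D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. \emph{FOCS}, 2017.

\bibitem{HM24} H. Huang and E. Mossel. Low degree hardness for broadcasting on trees. arXiv:2402.13359.

\bibitem{HM25} H. Huang and E. Mossel. Optimal low degree hardness for broadcasting on trees. \emph{COLT}, 2025. arXiv:2502.04861.

\bibitem{JV26} H. Jia and A. Vijayaraghavan. Low-degree method fails to predict robust subspace recovery. Preprint, 2026.

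\bibitem{KM22} F. Koehler and E. Mossel. Reconstruction on trees and low-degree polynomials. arXiv:2109.06915.

\bibitem{KMSSZ12} F. Krzakala, M. M\'ezard, F. Sausset, Y. F. Sun and L. Zdeborov\'a. Statistical-physics-based reconstruction in compressed sensing. \emph{Phys. Rev. X} 2, 2012.

\bibitem{KRU11} S. Kudekar, T. Richardson and R. Urbanke. Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC. \emph{IEEE Trans. Inform. Theory} 57, 2011.

\bibitem{Mao26} S. Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318.

\bibitem{MNS15} E. Mossel, J. Neeman and A. Sly. Reconstruction and estimation in the planted partition model. \emph{Probab. Theory Related Fields} 162, 2015.

\bibitem{RSWY23} C. Rush, F. Skerman, A. S. Wein and D. Yang. Is it easier to count communities than find them? \emph{ITCS}, 2023.

\bibitem{Sch08} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.

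\bibitem{SW22} T. Schramm and A. S. Wein. Computational barriers to estimation from low-degree polynomials. \emph{Ann. Statist.} 50, 2022.

\bibitem{SW25} Y. Sohn and A. S. Wein. Sharp phase transitions in estimation with low-degree polynomials. \emph{STOC}, 2025.

\bibitem{Tan81} R. M. Tanner. A recursive approach to low complexity codes. \emph{IEEE Trans. Inform. Theory} 27, 1981.

\bibitem{Wein25} A. S. Wein. Computational complexity of statistics: new insights from low-degree polynomials. arXiv:2506.10748.

\bibitem{ZSWB22} I. Zadik, M. J. Song, A. S. Wein and J. Bruna. Lattice-based methods surpass sum-of-squares in clustering. \emph{COLT}, 2022.

\end{thebibliography}

\end{document}
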